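\documentclass[reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathbb A}
\newcommand{\EE}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\eps}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\tH}{\tilde H}
\newcommand{\tK}{\tilde K}

\begin{document}

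\title[A smooth counterexample to the Hamiltonian Seifert conjecture]
{A $C^\infty$-smooth counterexample to the Hamiltonian Seifert conjecture
in $\R^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that $\R^4$ contains a $C^\infty$-smoothly embedded three-sphere
without closed characteristics. This settles the smooth Hamiltonian Seifert
conjecture in the last open dimension. The construction also yields smooth
volume-preserving flows without periodic orbits on all closed oriented
three-manifolds, and a counterexample to the local Weinstein conjecture in
dimension three.
\end{abstract}

\maketitle

\section{Introduction}

Does every compact regular level of a smooth function on $\R^{2n}$, $n\geq 2$,
contain a periodic orbit of the Hamiltonian flow? This question is known as the
Hamiltonian Seifert conjecture. We answer it in the negative for
$C^\infty$-smooth functions on $\R^4$.

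For $2n\geq 6$ the answer has been known since the 1990s. Smooth levels without
periodic orbits were found by Ginzburg, \cite{Gi1}, and Herman, \cite{He}, for
$2n\geq 8$, and by Ginzburg, \cite{Gi2}, for $2n=6$. Another construction is
due to Kerman, \cite{Ke}. In dimension four, the best previous result known to
us is the $C^2$-smooth example of Ginzburg and G\"urel, \cite{GG}, who
suggested that their method might reach $C^{2+\alpha}$. Their example is built
from a Denjoy flow on the torus, as are the aperiodic $C^1$-flows of
Schweitzer, \cite{Sc}, and G.~Kuperberg, \cite{KuG}, the latter being
volume-preserving. The smoothness of a Denjoy flow is limited by Denjoy's
theorem. For general vector fields this barrier was overcome by Harrison,
\cite{Ha}, in class $C^2$ and by K.~Kuperberg, \cite{KuK}, in class $C^\infty$,
but these constructions do not give volume-preserving flows.

On the positive side, periodic orbits exist on star-shaped levels, \cite{Ra},
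on levels of contact type, \cite{Vi}, and on almost every regular level of a
proper function, \cite{HZ,St}. Moreover, Fish and Hofer, \cite{FH}, proved that
the flow on a smooth compact regular level in $\R^4$ is never minimal. Our
example shows that the proper closed invariant subsets provided by their
theorem need not contain periodic orbits.

\section{Main Results}
\label{sec:main}

By the \emph{characteristics} of an embedding $i$ of a three-manifold into a
symplectic four-manifold $(W,\sigma)$ we mean the leaves of the line field
$\ker i^*\sigma$. All manifolds, maps and functions below are
$C^\infty$-smooth unless stated otherwise.

\begin{Theorem}
\label{thm:main}
Let $i\colon M\hookrightarrow W$ be an embedding of a closed three-manifold
into a symplectic four-manifold, with finitely many closed characteristics.
Then $i$ is isotopic to a $C^\infty$-smooth embedding without closed
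characteristics. For any $\alpha<1$, the new embedding can be taken arbitrarily
close to $i$ in the H\"older norm $C^{0,\alpha}$.
\end{Theorem}

An irrational ellipsoid in $\R^4$ has two closed characteristics. Applying the
theorem to it and extending the isotopy to $\R^4$, we arrive at

\begin{Theorem}
\label{thm:main2}
There is a $C^\infty$-smooth function on $\R^4$, equal to a positive definite
quadratic form outside a compact set, with a regular level which is
diffeomorphic to $S^3$ and contains no periodic orbit of the Hamiltonian flow.
\end{Theorem}

\begin{Corollary}
\label{cor:volume}
Every closed three-manifold with a volume form carries a nowhere vanishing,
volume-preserving, $C^\infty$-smooth vector field without periodic orbits.
\end{Corollary}

\begin{proof}
By \cite[Theorem 2 and Section 3]{KuG}, a closed oriented three-manifold $M$
has a smooth nowhere vanishing vector field $v$ which preserves some volume
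form and has finitely many closed orbits. Let $\omega$ be the contraction of
that form with $v$, and let $\lambda$ be a one-form with $\lambda(v)=1$. Then
$\omega+d(t\lambda)$ is symplectic near $M\times\{0\}$ in $M\times\R$. Theorem
\ref{thm:main} gives a closed nowhere vanishing two-form on $M$ whose kernel
has no closed leaves. The vector field dual to it with respect to the given
volume form is as required.
\end{proof}

The dynamical core of these results is a statement about the cylinder
$\A=\T\times\R$, where $\T=\R/\Z$, with the area form $dx\wedge dy$. An orbit is
called \emph{bounded} if it stays in a compact set for all times, positive and
negative.

\begin{Theorem}
\label{thm:cyl}
There is an area-preserving $C^\infty$-diffeomorphism of $\A$, equal outside a
compact set to a translation $(x,y)\mapsto(x,y+c)$ with $c>0$, which has a
bounded orbit but no periodic orbit.
\end{Theorem}

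Recall that a compact invariant set is \emph{isolated} if it is the largest
invariant set in some neighborhood of itself. Hryniewicz and Le Calvez,
\cite[Conjectures 1.1 and 1.5]{HL}, conjectured that a non-empty isolated
invariant set contains a periodic orbit, both for smooth Reeb flows in
dimension three (the local Weinstein conjecture) and for smooth Hamiltonian
diffeomorphisms of surfaces. Our construction disproves both statements.

\begin{Corollary}
\label{cor:local}
Every symplectic surface has a compactly supported Hamiltonian
$C^\infty$-diffeomorphism with a non-empty compact isolated invariant set
containing no periodic orbit. The standard contact three-sphere has a
$C^\infty$-smooth Reeb flow with such a set.
\end{Corollary}

\begin{Remark}
Theorem \ref{thm:main} is false with $C^1$ in place of $C^{0,\alpha}$, since a
hypersurface $C^1$-close to an ellipsoid is star-shaped. Our method relies on
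flat functions and says nothing about real analytic hypersurfaces.
\end{Remark}

\begin{Remark}
In the coordinate $e^{2\pi(y+ix)}$, the map of Theorem \ref{thm:cyl} extends to
a smooth diffeomorphism of $S^2$ whose only periodic points are a source and a
sink. Conservation of area on $\A$ forces some orbit to connect them, while the
bounded orbits do not. Hence Harrison's loxodromic mapping conjecture, as
stated in \cite{HP}, fails in class $C^\infty$.
\end{Remark}

Let us outline the proof of Theorem \ref{thm:cyl}. We begin with an explicit
model map $g$ which has a Lyapunov function and a rectangle of fixed points. An
arbitrarily small perturbation makes these points drift slowly around the
cylinder. We tune the perturbation so that the rescaled return map after one
revolution coincides, near its bounded orbits, with $g$ itself or with any
prescribed map close to $g$. The perturbation can then be repeated inside the
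return map, and so on. Each time the least period at least doubles, and in the
limit no periodic orbits remain.

The return map is assembled from many vertical shears separated by horizontal
ones. The main difficulty is that the horizontal shears can be prescribed only
in a thin band. The vertical shears, in order to be $C^r$-small, must be spread
over a much wider band, where they could create periodic orbits. We prevent
this by giving the shears random phases, which are lined up in the thin band
and cause cancellation outside it.

Several ingredients come from earlier work. Plugs and their mirror doubling go
back to Wilson, \cite{Wi}, and the use of a punctured torus to \cite{Sc}.
Realizing the plug as the graph of a multi-valued Hamiltonian is the approach
of \cite{GG}, which builds on \cite{KuG}. That renormalizations of maps close
to the identity can be essentially arbitrary was shown by Gonchenko, Turaev and
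Shilnikov, \cite{GTS,Tu}, and by Berger, Gourmelon and Helfter, \cite{BGH}.
The last paper, which is set in the non-conservative category, uses the same
kind of return map as we do. For approximation of Hamiltonian maps by shears
see Berger and Turaev, \cite{BT}, and for random product formulas see
\cite{Ca,AMM}. The passage to the limit is in the spirit of Anosov and Katok,
\cite{AK}. No results of these papers are used in the proof of Theorem
\ref{thm:main}.

In Section \ref{sec:plug} we reduce Theorem \ref{thm:main} to the existence of
a suitable time-periodic Hamiltonian on $\A$. In Section \ref{sec:model} we
introduce the model map and obtain this Hamiltonian, together with Theorem
\ref{thm:cyl} and Corollary \ref{cor:local}, from the fact that the model
reproduces itself (Proposition \ref{prop:D}). This fact is established in
Section \ref{sec:renorm}, up to an approximation lemma proved in Section
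\ref{sec:waves}.

\section{Proof of Theorem \ref{thm:main}: The Symplectic Plug}
\label{sec:plug}

The Hamiltonian vector field of a possibly multi-valued function $F$ on $\A$ is
$X_F=(\p_yF)\p_x-(\p_xF)\p_y$, and $\varphi_F^t$ is its flow. For the rest of
the paper we put $c=20$.

Let $S$ be a surface with an area form. We give $S\times\R^2$ the product
symplectic form, where $\R^2$ has coordinates $(p,y)$ and the form
$dp\wedge dy$. The characteristics of the embedding
$J_0\colon S\times\R\to S\times\R^2$, $J_0(z,y)=(z,0,y)$, are the vertical
lines $\{z\}\times\R$. An embedding $J\colon S\times\R\to S\times\R^2$ is a
\emph{semi-plug over $S$} if it has the following properties.
\begin{enumerate}
\item[P1.] $J$ is joined to $J_0$ by an isotopy of embeddings which is
stationary outside a compact set.
\item[P2.] $J$ has no closed characteristics.
\item[P3.] Some characteristic coming from $y=-\infty$ is \emph{trapped}, i.e.,
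does not reach $y=+\infty$.
\end{enumerate}
It is a \emph{plug} if, in addition, the following holds.
\begin{enumerate}
\item[P4.] A characteristic running from $y=-\infty$ to $y=+\infty$ begins and
ends on the same vertical line.
\end{enumerate}
Note that by (P1) the characteristics are the orbits of a nowhere vanishing
vector field equal to $\p_y$ outside a compact set.

\begin{Theorem}
\label{thm:plug}
There is a $C^\infty$-smooth plug over the standard plane $\R^2$.
\end{Theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Translate the plug $J$ so that the characteristic entering along the $y$-axis
is trapped. The maps $w\mapsto tJ(w/t)$ are again plugs. As $t\to0$, they
differ from $J_0$ on smaller and smaller boxes about the origin, are uniformly
Lipschitz, and converge to $J_0$ uniformly. Hence they converge in
$C^{0,\alpha}$.

Choose a point on each closed characteristic of $i$, and disjoint Darboux
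charts centered at these points in which $i(M)=\{p=0\}$. In each chart replace
$J_0$ by a small copy of $J$. Suppose that the new embedding has a closed
characteristic $\gamma$. By (P2), $\gamma$ does not lie in one box. By (P4),
each arc of $\gamma$ crossing a box has the same ends as a vertical segment.
Replacing the arcs by these segments gives a closed characteristic of $i$,
which must contain the axis of one of the boxes. So an arc of $\gamma$ in that
box joins the two ends of the axis. This is impossible, because the
characteristic entering along the axis is trapped.
\end{proof}

The plug will be obtained from the next proposition, proved in Section
\ref{sec:model}.

\begin{Proposition}
\label{prop:F}
There are a function $B$ on $\T$, with $B'\leq1$ and $B=0$ near $0$, and a
function $F=F_s(x,y)$ on $\A\times\R/c\Z$, vanishing for $|y|\geq4$, such that
\begin{enumerate}
\item[F1.] the vector field $\p_s+X_{F_s-x}$ has no periodic orbits;
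\item[F2.] this vector field has a bounded orbit;
\item[F3.] for $s\in[5,15]$, the value $F_s(x,y)$ lies between $0$ and $B(x)$.
\end{enumerate}
\end{Proposition}

\begin{proof}[Proof of Theorem \ref{thm:plug}]~

\emph{Step 1: A semi-plug over a torus.}
Let $\Sigma=\T\times\R/c\Z$ with the form $dz_1\wedge dz_2$. For $t\in[0,1]$
define
$$
j_t\colon\A\times\R/c\Z\to\Sigma\times\R^2,\qquad
j_t(x,y,s)=\big((x-tF,\;y-s),\;tF,\;y\big).
$$
These maps are embeddings, since $x=z_1+p$ and $s=y-z_2$. We identify their
domain with $\Sigma\times\R$ so that $j_0=J_0$. The pull-back of the symplectic
form by $j_1$ is $dx\wedge dy+d(F-x)\wedge ds$. Its kernel is spanned by
$\p_s+X_{F_s-x}$. Thus $j_1$ satisfies (P1) and (P2).

If every orbit starting on $\{y=-5\}$ reached $\{y=5\}$, the transit times
would be bounded by compactness. The union of these orbits would then be open
and closed, hence all of $\Sigma\times\R$, contrary to (F2). This proves (P3).

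Choose a small $e>0$ with $B=0$ on $[-2e,2e]$, and let
$D'=[-e,e]\times[9,11]\subset\Sigma$. Suppose that $y-s\in[9,11]$ modulo $c$.
Then either $|y|\geq4$ or $s\in[5,15]$ modulo $c$, and in both cases $F$ lies
between $0$ and $B(x)$. If $|x|\leq e$, this gives $F=0$. If $x\in(e,1-e)$,
then $x-B(x)\in(e,1-e)$ because $x-B(x)$ is non-decreasing, and so
$x-tF\in(e,1-e)$. Therefore $j_t=J_0$ on $D'\times\R$, and $j_t$ sends no other
point to $D'\times\R^2$. It follows that $j_1$ restricts to a semi-plug over
$\Sigma\smallsetminus D$, where $D$ is a closed disk in the interior of $D'$.

\emph{Step 2: Making the semi-plug thin.}
Say that a semi-plug has \emph{thickness $d$} if the isotopy in (P1) is
stationary outside $S\times(-d,d)$ and maps this set into $S\times(-d,d)^2$.
Lift $j_t$ to the torus $\R/k\Z\times\R/kc\Z$, remove one of the lifts of $D$,
and dilate all four coordinates by a factor $\varrho/k$. The result is a
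semi-plug over a torus with one hole, of area less than $c\varrho^2$ and
thickness $O(\varrho/k)$. Hence the area and the thickness can be made
simultaneously as small as we wish.

\emph{Step 3: Doubling.}
Translate a semi-plug of thickness $d$ by $-2d$ in the $y$-direction, and call
the result $J$. Keep $J$ on $\{y\leq0\}$, and on $\{y\geq0\}$ use the
composition of $(z,y)\mapsto J(z,-y)$ with the symplectic involution
$(z,p,y)\mapsto(z,-p,-y)$. The characteristic foliation of the new embedding is
symmetric under $y\mapsto-y$ and crosses $\{y=0\}$ in one direction only. Hence
we obtain a plug of thickness $3d$.

\emph{Step 4: Moving the plug to $\R^4$.}
An open punctured torus $S_1$ is a disk with two bands attached. Letting one
band pass over the other, we get an immersion $\iota\colon S_1\to\R^2$ and a
function $h$ on $S_1$ such that $(\iota,h)\colon S_1\to\R^3$ is an embedding.
Pull back the area form by $\iota$, and fix a compact torus with one hole
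$S_0\subset S_1$. For small $d>0$ the formula
$$
\Psi(z,p,y)=\big(\iota(\varphi_h^{-p}(z)),\;p,\;y+h(z)\big)
$$
defines a map $S_0\times[-d,d]^2\to\R^4$. It is symplectic, being the time-one
map of the Hamiltonian $-ph(z)$ followed by $\iota\times\id$. It is injective
on $S_0\times\{0\}$, and hence is an embedding if $d$ is small. It preserves
$p$, and on $\{p=0\}$ it sends vertical segments to vertical segments.

By Steps 2 and 3, there is a plug $J$ of thickness $d$ over a torus with one
hole $S$ whose area is less than that of $S_0$. By Moser's theorem, \cite{Mo},
$S$ embeds symplectically into the interior of $S_0$. Replace the inclusion of
the hyperplane $\{p=0\}\subset\R^4$ by $\Psi\circ J\circ(\Psi\circ J_0)^{-1}$ on
the set $\Psi(S\times\{0\}\times(-d,d))$. The resulting embedding satisfies
(P1). A characteristic entering this set along a vertical line either stays in
the set forever, or leaves it higher up on the same line. This gives (P2) and
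(P4). A vertical line through the entrance point of a trapped characteristic of
$J$ gives (P3).
\end{proof}

\section{Proofs of Theorem \ref{thm:cyl} and Proposition \ref{prop:F}}
\label{sec:model}

We write $T^t(x,y)=(x,y+t)$ and $R^t(x,y)=(x+t,y)$. The uniform $C^s$-norm is
denoted by $\|\cdot\|_s$. Differences of maps of $\A$ are computed using lifts
to $\R^2$.

\subsection{The model map}
Fix four functions as follows.
\begin{itemize}
\item $u\colon\T\to[0,2]$ is even, has integral $1$, equals $2$ on
$[-1/8,1/8]$, and vanishes exactly on $I=[1/3,2/3]$.
\item $\rho\colon\T\to[0,\infty)$ is even, has integral $1$, equals $1$ near
$0$, and is positive exactly on $(-1/8,1/8)$.
\item $\zeta\colon\R\to\R$ is odd and supported in $[-3,3]$. It satisfies
$\zeta(y)=y$ for $|y|\leq1$ and $|\zeta'(y)|<1$ for $|y|>1$. Moreover,
$\zeta'(y)=1-e^{-1/(y-1)}$ for $y>1$ close to $1$.
\item $\beta\colon\R\to[0,1]$ is even, vanishes to infinite order at $0$, is
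positive elsewhere, and equals $1$ outside $(-1,1)$.
\end{itemize}
The function $B(x)=\int_0^x(1-\rho)$ is odd and periodic, vanishes near $0$,
and has $B'\leq1$. Set
$$
H=y+(u(x)-1)\zeta(y),\qquad K=-x+(1-\beta(H))B(x),\qquad
g=\varphi_H^1\circ\varphi_K^c .
$$
For $|y|\geq3$ we have $H=y$ and $K=-x$. Thus $g=T^c$ outside a compact set.
For $|y|\leq1$ we have $H=u(x)y$. The derivative $\p_yH$ is non-negative and
vanishes exactly on $I\times[-1,1]$, and the zero set of $H$ is the union of
this rectangle and the circle $\{y=0\}$.

Differentiating $K$, we find that
\begin{equation}
\label{eq:XK}
X_K=\big[\beta(H)+(1-\beta(H))\rho\big]\,\p_y-\beta'(H)B\,X_H .
\end{equation}
Hence $dH(X_K)\geq0$, with equality exactly on the compact set
$$
\Lambda=\{H=0\}\cap\{1/8\leq x\leq7/8\},
$$
where in fact $X_K=0$. Consequently, the function
$$
\Delta=H\circ g-H
$$
is non-negative, vanishes exactly on $\Lambda$, and equals $c$ outside a
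compact set. All points of $I\times[-1,1]$ are fixed by $g$.

\begin{Lemma}
\label{lem:E}
The map $E=g\circ T^{-c}$ is the time-one map of a compactly supported
Hamiltonian $\Gamma_t$ such that $\int_\T\Gamma_t(x,y)\,dx=0$ for all $t$ and
$y$.
\end{Lemma}

\begin{proof}
The class of such time-one maps is closed under composition and under
conjugation by translations. The isotopies $R^{-t}\circ\varphi_H^t$ and
$T^{-t}\circ\varphi_K^t$ are generated by $(H-y)\circ R^t$ and
$(K+x)\circ T^t$. These Hamiltonians have compact support. They have zero mean
in $x$, because $\int u=1$ and $K+x$ is odd in $x$. As $R^{-1}=\id$, the class
contains $\varphi_H^1$ and $T^{-c}\circ\varphi_K^c$, and therefore $E$.
\end{proof}

\subsection{Localization of bounded orbits}
Consider the rectangles
$$
Q=[1/10,9/10]\times[-2,2],\qquad Q'=[1/12,11/12]\times[-3,3].
$$
Then $\Lambda\subset\Int Q$. By a \emph{gap shear} we mean a map
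$V(x,y)=(x,y+\psi(x))$, where $\psi\geq0$ is supported in $[-1/16,1/16]$. A gap
shear is the identity on $Q'$ and satisfies $H\circ V\geq H$. We allow
$V=\id$, and we impose no bound on $\psi$.

\begin{Lemma}
\label{lem:iso}
There is $\mu>0$ with the following property. If $V$ is a gap shear and $f$ is
a diffeomorphism of $\A$ with $H\circ f\geq H\circ g\circ V-\mu$, then all
bounded orbits of $f$ lie in $\Int Q$.
\end{Lemma}

\begin{proof}
Choose $d>0$ with $\{\Delta\leq4d\}\subset\Int Q$, and then $\mu\in(0,d)$ with
$\{\Delta\leq2\mu\}\subset\{|H|\leq d\}$. Let $(z_k)$ be a bounded orbit and
$h_k=H(z_k)$. By assumption,
\begin{equation}
\label{eq:hk}
h_{k+1}\geq h_k+\Delta(Vz_k)-\mu .
\end{equation}
If $\Delta(Vz_k)\leq2\mu$, then $Vz_k\in Q$, so $Vz_k=z_k$ and $|h_k|\leq d$.
Thus $|h_k|>d$ implies $h_{k+1}>h_k+\mu$. If some $h_k>d$, the sequence
therefore tends to $+\infty$. If some $h_k<-2d$, then $h_{k-1}<-d$ by
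\eqref{eq:hk}, hence $h_{k-1}<h_k-\mu$, and the sequence tends to $-\infty$ in
backward time. So $-2d\leq h_k\leq d$ for all $k$. Now \eqref{eq:hk} gives
$\Delta(Vz_k)\leq4d$, whence $z_k=Vz_k\in\Int Q$.
\end{proof}

We also need a standard way of cutting off a map close to the identity.

\begin{Lemma}
\label{lem:cut}
To every area-preserving map $D\colon Q'\to\A$ which is sufficiently
$C^1$-close to the inclusion one can assign, continuously in the
$C^\infty$-topology, a diffeomorphism $\cC(D)$ of $\A$ such that
\begin{enumerate}
\item[C1.] $\cC(D)=D$ on $Q$;
\item[C2.] $\cC(D)$ is generated by a time-dependent Hamiltonian supported in
$Q'$;
\item[C3.] for each $r\geq1$, we have
$\|\cC(D)-\id\|_r\leq C_r\|D-\id\|_{C^r(Q')}$ whenever the last norm is at most
$1$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Write $D(x,y)=(X,Y)$, and fix a rectangle $Q''$ with
$Q\subset\Int Q''$ and $Q''\subset\Int Q'$. The pair $(x,Y)$ is a coordinate
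system on $Q'$ whose range contains $Q''$. The form $(X-x)\,dY+(y-Y)\,dx$ is
closed, so on $Q''$ it equals $dS(x,Y)$, where $S$ vanishes at the center. In
the setting of (C3), $\|S\|_{r+1}\leq C_r\|D-\id\|_{C^r(Q')}$. Let $\hat S$ be
the product of $S$ and a fixed cut-off function, equal to $1$ near $Q$ and
supported in $\Int Q''$. The equations $X=x+t\p_Y\hat S$ and $y=Y+t\p_x\hat S$,
$t\in[0,1]$, define a symplectic isotopy supported in $Q''$. It is Hamiltonian
because $Q''$ is a disk. Let $\cC(D)$ be its time-one map.
\end{proof}

\subsection{The limit construction}
Let $\cX$ be the space of area-preserving maps $f\colon\A\to\A$ such that
$\|f-g\|_s<\infty$ for all $s$ and $\|f-g\|_1\leq\mu_0$. Here $\mu_0>0$ is so
small that every such $f$ is a diffeomorphism with $|H\circ f-H\circ g|\leq\mu$.
The norms $\|\cdot\|_s$ make $\cX$ a complete metrizable space. By Lemma
\ref{lem:iso}, the bounded orbits of every $f\in\cX$ lie in $\Int Q$.

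The following proposition, proved in Section \ref{sec:renorm}, is the key step.

\begin{Proposition}
\label{prop:D}
For every neighborhood $\cU$ of $g$ in $\cX$ there are a neighborhood $\cV$ of
$g$ and a continuous map $\cD\colon\cV\to\cU$ such that, for all $f\in\cV$,
\begin{enumerate}
\item[D1.] if $f$ has a bounded orbit, then so does $\cD(f)$;
\item[D2.] if $\cD(f)$ has a periodic orbit of period $q$, then $f$ has a
periodic orbit of period at most $q/2$.
\end{enumerate}
\end{Proposition}

\begin{proof}[Proof of Theorem \ref{thm:cyl}]
Let $\cO_m\subset\cX$ be the set of maps without periodic orbits of period less
than $2^m$. Since $Q$ is compact, $\cO_m$ is open, and the set of maps in $\cX$
having a bounded orbit is closed.

Fix a complete metric on $\cX$. Let $\Theta_0$ be the identity map of $\cX$ and
let $\cB_0$ be a small closed ball about $g$. Suppose that
$\Theta_m=\cD_1\circ\dots\circ\cD_m$ has been defined near $g$, and that
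$\cB_m$ is a closed ball about $f_m=\Theta_m(g)$. Proposition \ref{prop:D},
applied to $\cU=\Theta_m^{-1}(\Int\cB_m)$, gives a map $\cD_{m+1}$, and we put
$\Theta_{m+1}=\Theta_m\circ\cD_{m+1}$. Then $f_{m+1}\in\Int\cB_m$. By (D2),
used $m+1$ times, $f_{m+1}\in\cO_{m+1}$. Choose a closed ball
$\cB_{m+1}\subset\cB_m\cap\cO_{m+1}$ about $f_{m+1}$ of radius at most
$2^{-m}$.

The maps $f_m$ converge to a map $f_\infty\in\bigcap\cB_m$, which has no
periodic orbits. Since $g$ has fixed points, each $f_m$ has a bounded orbit by
(D1). Hence so does $f_\infty$. Finally, let
\begin{equation}
\label{eq:f}
f=g\circ Z,\qquad Z=\cC(g^{-1}\circ f_\infty).
\end{equation}
If $\cB_0$ is small enough, $Z$ is defined and $f\in\cX$. As $f=f_\infty$ on
$Q$, these two maps have the same bounded orbits. Outside a compact set
$f=T^c$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:F}]
Let $f$ and $Z$ be as in \eqref{eq:f}. By (C2) and the proof of Lemma
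\ref{lem:E}, $Z\circ\varphi_H^1$ is the time-one map of a Hamiltonian $A_s$
supported in $\{|y|\leq3\}$. After a reparametrization, $A_s=0$ for $s$ outside
a compact subset of $(0,1)$. Put
$$
F_s=(1-\beta(H))B+A_s\circ\varphi_K^{-s},\qquad 0\leq s\leq c.
$$
This is a smooth function on $\A\times\R/c\Z$, and it satisfies (F3). It
vanishes for $|y|\geq4$, because $X_K=\p_y$ for $|y|\geq3$. The time-$c$ map of
$F_s-x=K+A_s\circ\varphi_K^{-s}$ is
$\varphi_K^c\circ Z\circ\varphi_H^1=\varphi_H^{-1}\circ f\circ\varphi_H^1$.
This gives (F1) and (F2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:local}]
Let $f=E\circ T^c\circ Z$ be as in \eqref{eq:f}, and let $V$ be a gap shear
with $\int\psi=c$. The shear $T^c\circ V^{-1}$ equals $T^c$ on $Q'$ and is
generated by a single-valued function of $x$. Cut this function off for large
$|y|$, and substitute its time-one map for $T^c$ in the formula for $f$. We get
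a compactly supported Hamiltonian diffeomorphism of $\A$ equal to $f$ on $Q$.
Its largest invariant subset of $Q$ is non-empty and compact, lies in $\Int Q$,
and contains no periodic orbit. After the area form is rescaled, a compact
annulus embeds symplectically into any given surface. This proves the first
assertion.

In particular, we obtain a compactly supported Hamiltonian $G_t$, $t\in\T$, on
$\R^2$ whose time-one map has such an invariant set. In the round sphere with
Hopf circles of action $C$, the complement of one Hopf circle is
$\T\times\{\pi(x^2+y^2)<C\}$ with the contact form
$C\,dt+(x\,dy-y\,dx)/2$. If $C$ is large, adding $\tau G_t\,dt$ gives a contact
form on $S^3$ for every $\tau\in[0,1]$. By Gray's theorem, the contact
structure remains standard. For $\tau=1$ the Reeb field on the solid torus is a
positive multiple of $\p_t+X_{G_t}$, and the suspension of our invariant set is
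as required.
\end{proof}

\section{Proof of Proposition \ref{prop:D}}
\label{sec:renorm}

Fix $r\geq1$ such that $\cU$ contains a $C^r$-neighborhood of $g$ in $\cX$. The
construction depends on a large integer $n$, and we put $N=n^3$. All limits are
taken as $n\to\infty$. Implied constants may depend on $r$ and on the number of
derivatives taken, but not on $n$ or on the index $j$ used below.

\subsection{Approximation by waves}
We first describe the maps from which the return map will be composed. Suppose
that for each large $n$ we are given a number $L$ and functions
$\chi_n,w_1,\dots,w_N$ on $\R$, all depending on $n$, such that
\begin{enumerate}
\item[W1.] $L\to\infty$, and on $[-L,L]$ we have $\chi_n=1$ and $w_j=0$;
\item[W2.] $\chi_n$ is supported in $[-n^b,n^b]$, where $b$ is independent of
$n$;
\item[W3.] $\|\chi_n\|_s=O(1)$ and $\|w_j'\|_s=O(1)$ for every $s$.
\end{enumerate}
Fix a function $\nu$ supported in $[-1,1]$, with $\nu=1$ on $[-1/2,1/2]$ and
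$\int\nu=0$. A \emph{wave} with index $j$ is a function on $\A$ of the form
\begin{equation}
\label{eq:wave}
G_j=\alpha_j\chi_n(y)\cos2\pi\Big(m_j\big(x-w_j(y)\big)+l_jL\zeta(y/L)
+\xi_j\big(1-\nu(y/L)\big)+\vartheta_j\Big),
\end{equation}
where $m_j$ is a non-zero integer, the other parameters are real, and
$$
|m_j|,|l_j|\leq n,\qquad|\alpha_j|,|\xi_j|\leq1 .
$$
For $|y|\leq L/2$ this is the plane wave
$\alpha_j\cos2\pi(m_jx+l_jy+\vartheta_j)$.

\begin{Lemma}
\label{lem:waves}
Assume (W1)--(W3), and let $k>0$. For every large $n$ there are waves
$G_1,\dots,G_N$ such that $W=\varphi^1_{G_N}\circ\dots\circ\varphi^1_{G_1}$
satisfies
$$
\|W-E\|_0\to0\quad\text{and}\quad
\|W^{-1}\circ E-\id\|_{C^s(T^cQ')}=O(n^{-k})\ \text{ for every }s.
$$
\end{Lemma}

The first estimate holds on the whole cylinder. The lemma is proved in Section
\ref{sec:waves}.

\subsection{Slow and fast intervals}
Set
\begin{equation}
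\label{eq:param}
\delta=N^{-r-2},\qquad\eps=\delta^{4r},\qquad a=\eps^2\delta^2,\qquad
L=\delta/\eps .
\end{equation}
Each of these numbers is a fixed power of $n$.

The function $\theta_0(x)=\int_0^xdx/u$ maps $(-1/3,1/3)$ diffeomorphically
onto $\R$. Let $I_0=\theta_0^{-1}([-5,5])$. Fix a function
$u_0\colon\T\to[0,1]$, equal to $1$ near $I$ and supported in
$\{u<1\}\smallsetminus I_0$.

Divide $I$ into $2N+1$ equal intervals. Going from left to right, call them
alternately \emph{slow} and \emph{fast}, starting with a slow one. Let $x_j$ be
the midpoint of the $j$th fast interval, $1\leq j\leq N$, and let $x_{N+1}=1$.
Let $u_j\colon\T\to[0,1]$ be a rescaled copy of a fixed bump function,
supported in the $j$th fast interval and equal to $1$ on its middle half. Put
$$
v=u+\eps u_0+(\delta-\eps)\sum_{j=1}^Nu_j,\qquad H_1=y+(v(x)-1)\zeta(y).
$$
For large $n$ we have $\eps\leq v\leq2$. Moreover, $v=u$ on $I_0$, $v=\eps$ on
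the slow intervals, and $v=\delta$ on the middle halves of the fast ones. Also,
$\|H_1-H\|_{r+1}=O(\delta N^{r+1})\to0$.

Let $p=\p_yH_1$. Where $v\leq1$, both terms in
\begin{equation}
\label{eq:p}
p=v+(1-v)(1-\zeta')
\end{equation}
are non-negative. Where $v\geq1$, we have $p\geq1+\min\zeta'>0$. Hence
$\eps\leq p\leq2$, and every level $\{H_1=h\}$ is a graph over $\T$. The time
which the flow of $H_1$ takes to go from $x=0$ to $x=x_j$ along this level is
$$
\tau_j^0(h)=\int_0^{x_j}\frac{dx}{p},\qquad1\leq j\leq N+1 .
$$
If $|h|\leq\eps$, the level lies in $\{|y|\leq1\}$, where $p=v(x)$. Thus
$\tau_j^0$ is constant on $[-\eps,\eps]$.

Fix a function $\chi$ supported in $[-1/2,1/2]$ and equal to $1$ on
$[-1/4,1/4]$, and set
$$
w_j(\eta)=\tau_j^0(a\eta)-\tau_j^0(0),\qquad\chi_n(\eta)=\chi(a\eta/\delta).
$$
By \eqref{eq:param}, conditions (W1), (W2) and the first half of (W3) hold. Let
us verify the second half.

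Put $\gamma=1/(4r)$, so that $\eps^\gamma=\delta$. The formula for $\zeta'$
near $y=1$ shows that $|\zeta^{(i+1)}|\leq C_i(1-\zeta')^{1-\gamma}$ on $\R$
for every $i\geq1$. Since $\p_y^ip=(v-1)\zeta^{(i+1)}$, we get
$|\p_y^ip|=O(p^{1-\gamma})$. This follows from \eqref{eq:p} where $v\leq1$, and
from the lower bound on $p$ where $v\geq1$. Hence
$|\p_y^ip|/p=O(\delta^{-1})$. Now
$$
\frac{d^s\tau_j^0}{dh^s}=\int_0^{x_j}(p^{-1}\p_y)^s(p^{-1})\,dx ,
$$
and the integrand is a linear combination of products of $p^{-1-s}$ with at
most $s$ factors $\p_y^ip/p$. Therefore, for $s\geq1$,
$$
|w_j^{(s)}|=O(a^s\eps^{-1-s}\delta^{-s})=O(\eps^{s-1}\delta^s)=O(1).
$$
This proves (W3).

We fix $k$ so large that
\begin{equation}
\label{eq:k}
a^{-r}n^{-k}\to0,
\end{equation}
and take the waves $G_j$ and the map $W$ given by Lemma \ref{lem:waves}.

\subsection{The horizontal shears}
Next we adjust the travel times to match the phases of the waves. Choose
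$\xi_{N+1}\in[0,1]$ with $\tau^0_{N+1}(0)+\xi_{N+1}\in\Z$. Let $\omega_0=0$,
$\omega_{N+1}(\eta)=\xi_{N+1}\nu(\eta/L)$, and
$$
\omega_j(\eta)=\frac{\xi_j\nu(\eta/L)-l_jL\zeta(\eta/L)}{m_j},
\qquad1\leq j\leq N.
$$
All these functions have zero integral. Hence
$$
\Omega_j(t)=\int_{-\infty}^t(\omega_j-\omega_{j-1})(Lt')\,dt'
$$
is supported in $[-3,3]$, and $\|\Omega_j\|_s=O(nL)$ for every $s$.

For $1\leq j\leq N+1$, let $b_j$ be a rescaled copy of a fixed bump function,
supported inside the $j$th slow interval and having integral $1$. Over this
interval, and for $|h|\leq\eps$, the level $\{H_1=h\}$ is the segment
$y=h/\eps$. We replace it by the curve
\begin{equation}
\label{eq:level}
y=h/\eps+aL\,b_j(x)\,\Omega_j\big(h/(aL)\big).
\end{equation}
Note that $aL=\eps\delta^3$. In the variables $\hat x=x/\delta^3$,
$\hat y=y/\delta^3$ and $\hat h=h/(\eps\delta^3)$, this equation reads
$$
\hat y=\hat h+\eps\,b_j(\delta^3\hat x)\,\Omega_j(\hat h).
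$$
Every $C^s$-norm of the last term is $O(\eps NnL)=O(Nn\delta)$, which tends to
zero. So the equation has a unique solution $\hat h(\hat x,\hat y)$, and
$\hat h-\hat y\to0$ in every $C^s$. Thus the curves \eqref{eq:level} are the
levels of a new function $\tH$. It differs from $H_1$ only over the slow
intervals and for $|y|\leq3\delta^3$. It satisfies $\p_y\tH>0$ and
$\|\tH-H_1\|_{r+1}=o(\eps\delta^{-3r})$. Therefore,
\begin{equation}
\label{eq:tH}
\|\tH-H\|_{r+1}\to0 .
\end{equation}

The travel time along a level is $\int\p_hy\,dx$. By \eqref{eq:level}, the
$j$th slow interval now contributes an additional
$(\omega_j-\omega_{j-1})(h/a)$. Hence the time $\tau_j(h)$ which the flow of
$\tH$ takes to go from $x=0$ to $x=x_j$ is given by
\begin{equation}
\label{eq:tau}
\tau_j(a\eta)=\tau_j^0(0)+w_j(\eta)+\omega_j(\eta).
\end{equation}
Comparing this with \eqref{eq:wave}, we see that, for suitable constants
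$\vartheta_j'$,
\begin{equation}
\label{eq:wave2}
G_j(\theta,\eta)=\alpha_j\,\chi(a\eta/\delta)
\cos2\pi\big(m_j(\theta-\tau_j(a\eta))+\vartheta_j'\big).
\end{equation}
It also follows from \eqref{eq:tau} that the map
$$
S(\theta,\eta)=\big(\theta-\tau_{N+1}(a\eta),\,\eta\big)
$$
of $\A$ is the identity for $|\eta|\leq L/2$.

On the universal cover $\R^2$ of $\A$, let $\theta$ be the time along the flow
of $\tH$, measured from $\{x=0\}$, and let $\eta=\tH/a$. These are global
coordinates, and $dx\wedge dy=a\,d\theta\wedge d\eta$. The map
$\varphi^1_{\tH}$ adds $1$ to $\theta$. Thus it preserves
$$
\Pi=(\theta\bmod1,\ \eta)\colon\R^2\to\A .
$$
Since $\theta(x+1,y)=\theta(x,y)+\tau_{N+1}(\tH(x,y))$, we have
\begin{equation}
\label{eq:deck}
\Pi(x-1,y)=S(\Pi(x,y)).
\end{equation}

\subsection{The vertical shears}
\label{sec:kicks}
Consider the closed band $\cA=\{|\tH|\leq\delta\}$. Over the middle half of the
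$j$th fast interval, $\cA$ is the set $\{|y|\leq1\}$, and on it
$$
\tH=\delta y,\qquad\theta=\tau_j(\tH)+(x-x_j)/\delta .
$$
By \eqref{eq:wave2}, the function $a\,G_j\circ\Pi$ coincides on this set with
$$
\hat G_j(x,y)=a\alpha_j\,\chi(y)\cos2\pi\big(m_j(x-x_j)/\delta+\vartheta_j'\big).
$$
Hence $\Pi$ carries the flow of $\hat G_j$ on this set to the flow of $G_j$. We
regard $\hat G_j$ as a function on $\R^2$. It is invariant under $R^\delta$.

Fix a function $\kappa$ equal to $0$ on $(-\infty,0]$ and to $1$ on
$[1,\infty)$. Let $\Phi_j$ be the time-one map of
$\kappa((x-x_j)/\delta)\hat G_j$. The $C^{r+1}$-norms of this Hamiltonian and
of $\hat G_j$ are
\begin{equation}
\label{eq:kick}
O\big(a(n/\delta)^{r+1}\big)=O(\delta^{6r})=o(\delta).
\end{equation}
In particular, their flows move points by less than $\delta$ in unit time. So
$\Phi_j^{\pm1}=\varphi_{\hat G_j}^{\pm1}$ for $x\geq x_j+2\delta$, while
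$\Phi_j=\id$ for $x\leq x_j$. It follows that
$R^{-\delta}\circ\Phi_j\circ R^\delta\circ\Phi_j^{-1}$ is supported in the box
$$
[x_j-\delta,x_j+2\delta]\times[-1/2,1/2].
$$
These boxes are disjoint and lie in the interior of $\cA$. Define an
area-preserving diffeomorphism of $\A$ by
$$
P=\varphi^1_{\tH}\circ\prod_{j=1}^N
\big(R^{-\delta}\circ\Phi_j\circ R^\delta\circ\Phi_j^{-1}\big).
$$
By \eqref{eq:tH} and \eqref{eq:kick}, $\|P-\varphi_H^1\|_r\to0$. The map $P$
preserves $\cA$, and it preserves $\tH$ outside $\cA$.

The fast intervals are much longer than $\delta$. Hence on
$\cA\cap\{|x-x_j|\leq10\delta\}$ we have $\varphi_{\tH}^1=R^\delta$ and
$P=\Phi_j\circ R^\delta\circ\Phi_j^{-1}$. In particular, no orbit stays in the
box. If $z\in\cA$ and $x_j-2\delta\leq x(z)<x_j-\delta$, then
$$
P^5(z)=\Phi_j(R^{5\delta}z)=\varphi^1_{\hat G_j}(R^{5\delta}z),
$$
and this point is to the right of the box. We conclude that \emph{when an orbit
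of $P$ in $\cA$ crosses the $j$th fast interval, the value of $\Pi$ changes by
the map $\varphi_{G_j}^1$.}

\subsection{The definition of $\cD$}
For large $n$, the part of $\cA$ over $I_0$ lies in $\{|y|\leq1\}$. There
$$
\theta=\theta_0(x),\qquad\eta=u(x)y/a .
$$
We call this part the \emph{entrance zone}, and we use these coordinates on it.
Besides $P$, the map $\cD(f)$ has three more factors.

First, let $\tilde\beta(h)=\beta(\max\{|h|-\delta,0\})$ and
$$
\tK=-x+(1-\tilde\beta(\tH))B .
$$
As $\beta$ is flat at $0$, the function $\tilde\beta$ is smooth and converges
to $\beta$ in every $C^s$. Thus $\|\varphi^c_{\tK}-\varphi^c_K\|_r\to0$.
Formula \eqref{eq:XK} holds for $\tK$, with $\tH$ and $\tilde\beta$ in place of
$H$ and $\beta$. It shows that $\tH$ is non-decreasing along the flow of $\tK$,
is strictly increasing outside $\cA$, and that $X_{\tK}=\rho\,\p_y$ on $\cA$.

Second, fix a function $\lambda\geq0$ supported in $[-1,1]$, with
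$\lambda(t)+\lambda(t-1)=1$ for $t\in[0,1]$. Let
$$
U(x,y)=\big(x,\;y+ac\,\lambda(\theta_0(x))/u(x)\big)
$$
for $x\in I_0$, and $U=\id$ elsewhere. Then $\|U-\id\|_r\to0$ and
$\tH\circ U\geq\tH$.

Third, for $f$ close to $g$, put
$$
Z_f=\cC\big(T^{-c}\circ W^{-1}\circ f\big).
$$
Since $g=E\circ T^c$, Lemmas \ref{lem:waves} and \ref{lem:cut} show that $Z_g$
is defined and that $\|Z_g-\id\|_r=O(n^{-k})$. Let $\tilde Z_f$ be the copy of
$Z_f$, in the coordinates $(\theta\bmod1,\eta)$, supported in the part
$\{-3<\theta<-2,\ |\eta|\leq3\}$ of the entrance zone. It preserves area. The
coordinates $(\theta,a\eta)$ on the entrance zone are given by formulas
independent of $n$. Hence, by \eqref{eq:k},
$$
\|\tilde Z_g-\id\|_r=O(a^{-r}n^{-k})\to0 .
$$

We now set
$$
\cD(f)=P\circ U\circ\varphi_{\tK}^c\circ\tilde Z_f .
$$
Outside a compact set this map equals $U\circ T^c$. The estimates above show
that $\|\cD(g)-g\|_r\to0$. By Lemma \ref{lem:waves}, we also have
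$\|W\circ T^c\circ Z_g-g\|_0\to0$.

Fix $n$ so large that all the preceding statements hold, that $\cD(g)$ is an
interior point of $\cU$, and that the inequality
\begin{equation}
\label{eq:mu}
\|H\circ W\circ T^c\circ Z_f-H\circ g\|_0<\mu
\end{equation}
holds for $f=g$. Only the factor $\tilde Z_f$ depends on $f$, and it does so
continuously. Hence there is a neighborhood $\cV$ of $g$ on which $\cD$ is
defined and continuous, takes values in $\cU$, and \eqref{eq:mu} holds.

\subsection{The return map}
Let $f\in\cV$ and $\tilde f=\cD(f)$. It remains to prove (D1) and (D2).

\emph{Step 1: Periodic orbits of $\tilde f$ lie in $\cA$.}
Consider the continuous function
$\max\{\tH-\delta,0\}+\min\{\tH+\delta,0\}$, whose zero set is $\cA$. It is
preserved by $\tilde Z_f$ and $P$, and is not decreased by $U$ or
$\varphi^c_{\tK}$. Outside $\cA$ it is strictly increased by $\varphi^c_{\tK}$.
Hence it vanishes along any periodic orbit.

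For the same reason, if $z$ and $\tilde f(z)$ lie in $\cA$, then so do all the
intermediate points, including the segment of the flow of $\tK$. On this
segment $X_{\tK}=\rho\,\p_y$.

\emph{Step 2: One revolution.}
Let $\cA_0$ be the part $\{-4\leq\theta<-3\}$ of the entrance zone. The map
$\Pi$ identifies it with $\T\times[-\delta/a,\delta/a]$. An orbit which stays
in $\cA$ keeps going around the cylinder and meets $\cA_0$ once per revolution.
Consecutive visits are at least two iterations apart. Let us follow the value
of $\Pi$ during one revolution.

In the entrance zone each iteration adds $1$ to $\theta$. When
$\theta\in[-3,-2)$, the map $Z_f$ is applied. The maps $\varphi_{\tK}^c$ and
$U$ act only at the two iterations with $\theta\in[-1,0)$ and
$\theta\in[0,1)$, and they change only $\eta$. The total contribution of $U$ to
$\eta$ is $c$. On the support of $\rho$ we have $u=2$ and $x=2\theta$. So the
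total contribution of $\varphi_{\tK}^c$ is the gap shear $V$ with
$$
\psi(\theta)=2c\,\rho(2\theta)/a,\qquad|\theta|\leq1/16 .
$$
From then on the orbit moves under $P$. By Section \ref{sec:kicks}, the fast
intervals contribute $\varphi_{G_1}^1,\dots,\varphi^1_{G_N}$, in this order.
Finally, the orbit reaches the next lift of $\cA_0$, and \eqref{eq:deck}
contributes $S$. Thus consecutive visits to $\cA_0$ are related by the
diffeomorphism
$$
\cR=S\circ W\circ T^c\circ V\circ Z_f
$$
of $\A$.

Conversely, let $z\in\cA_0$ and $\Pi(z)\in Q$. Then $Z_f(\Pi(z))\in Q'$, so $V$
has no effect, and $|\eta|\leq3+c<\delta/a$ while the orbit of $z$ crosses the
entrance zone. Since $P$ preserves $\cA$, this orbit does stay in $\cA$ until
it returns to $\cA_0$, at the point corresponding to $\cR(\Pi(z))$.

\emph{Step 3: The maps $\cR$ and $f$ have the same bounded orbits.}
On $Q$ we have $V\circ Z_f=Z_f=T^{-c}\circ W^{-1}\circ f$. Since
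$f(Q)\subset\{|y|\leq L/2\}$, where $S=\id$, it follows that $\cR=f$ on $Q$.

Furthermore, $H\circ S=H$. Indeed, $S$ preserves $y$, and $H=y$ wherever $S$
differs from the identity. The maps $V$ and $Z_f$ commute, having disjoint
supports. Hence \eqref{eq:mu} gives
$$
H\circ\cR=H\circ W\circ T^c\circ Z_f\circ V\geq H\circ g\circ V-\mu .
$$
By Lemma \ref{lem:iso}, the bounded orbits of $\cR$ lie in $Q$, as do those of
$f$. This proves the claim.

\emph{Step 4: Conclusion.}
A bounded orbit of $f$ is an orbit of $\cR$ in $Q$. By Step 2, it gives a
forward orbit of $\tilde f$ in the compact set $\cA$. The $\omega$-limit set of
the latter consists of bounded orbits, which proves (D1). By Steps 1 and 2, a
periodic orbit of $\tilde f$ of period $q$ gives a periodic orbit of $\cR$ of
period at most $q/2$. By Step 3, this is a periodic orbit of $f$. This proves
(D2) and the proposition. \qed

\section{Proof of Lemma \ref{lem:waves}}
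\label{sec:waves}

In this section, $O_*(e_n)$ denotes a quantity whose $C^s$-norm is $O(e_n)$ for
every $s$. We use two elementary estimates.

First, by (W3), all derivatives of positive order of the phase in
\eqref{eq:wave} are $O(|m_j|+|l_j|)$. Hence
\begin{equation}
\label{eq:Gnorm}
\|G_j\|_s\leq C_s|\alpha_j|\,(|m_j|+|l_j|)^s .
\end{equation}
This does not use the bound $|m_j|,|l_j|\leq n$.

Second, let $Y_i$ be a finite sequence of vector fields, depending on $n$, such
that $\sum_i\|Y_i\|_s=O(e_n)$ for every $s$, where $e_n\leq1$. Then the
composition $C$ of their time-one maps satisfies
\begin{equation}
\label{eq:comp}
C^{\pm1}=\id+O_*(e_n),\qquad C=\id+\sum_iY_i+O_*(e_n^2).
\end{equation}
Indeed, $C$ is the final map of the flow $C_t$ of a time-dependent field $Y_t$
with $\int\|Y_t\|_s\,dt=O(e_n)$. Gronwall's inequality, applied to the
variational equations, gives the first estimate for all $C_t$. The second
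follows from $C-\id-\int Y_t\,dt=\int(Y_t\circ C_t-Y_t)\,dt$.

\subsection{A random approximation}
We first choose the last $n$ waves. Let $\Gamma_t$ be as in Lemma \ref{lem:E}.
Since it has zero mean in $x$,
$$
\Gamma_t(x,y)=\sum_{m\neq0}\int_\R\hat\Gamma_t(m,l)\,e^{2\pi i(mx+ly)}\,dl .
$$
The function $A(m,l)=\max_t|\hat\Gamma_t(m,l)|$ decays faster than any power of
$|m|+|l|$. Let $\bar A=\sum_{m\neq0}\int A(m,l)\,dl$.

For $i=1,\dots,n$, independently, we choose a random function $G^{(i)}$ of the
form \eqref{eq:wave} with index $j=N-n+i$. Draw $(m_j,l_j)$ with probability
density $A/\bar A$, and let
$$
\alpha_j=\frac{\bar A\,|\hat\Gamma_{i/n}(m_j,l_j)|}{n\,A(m_j,l_j)}
\leq\frac{\bar A}{n},\qquad
2\pi\vartheta_j=\arg\hat\Gamma_{i/n}(m_j,l_j).
$$
Draw $\xi_j$ uniformly from $[-1/2,1/2]$, independently of $(m_j,l_j)$. Writing
$\operatorname{sinc}t=\sin(\pi t)/(\pi t)$, we get
$$
n\,\EE\,G^{(i)}(x,y)=\chi_n(y)\,\Gamma_{i/n}\big(x-w_j(y),\,L\zeta(y/L)\big)\,
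\operatorname{sinc}\big(1-\nu(y/L)\big).
$$
For large $n$, the support of $\Gamma$ lies in $\{|y|\leq L/2\}$, where the
last factor is $1$. Hence, by (W1), the right-hand side equals
$\Gamma_{i/n}(x,y)$ for $|y|\leq L$. For $|y|\geq L$ the last factor vanishes.
Therefore
\begin{equation}
\label{eq:mean}
\EE\,G^{(i)}=\Gamma_{i/n}/n\qquad\text{on all of }\A ,
\end{equation}
whatever the functions $w_j$ are. This identity is the purpose of the random
phases $\xi_j$.

Let $Y_i=X_{G^{(i)}}$ and $q_i=|m_j|+|l_j|$. The $q_i$ have a common
distribution, independent of $n$, with finite moments of all orders. By
\eqref{eq:Gnorm}, $\|Y_i\|_s\leq C_sq_i^{s+1}/n$. By Markov's inequality, with
probability at least $1/2$ we have
\begin{equation}
\label{eq:event1}
\frac1n\sum_{i=1}^nq_i^s\leq2^{s+1}\,\EE\,q_1^s
\qquad\text{for all integers }s\geq1 .
\end{equation}

For $z\in\A$, let $z_i$ be the image of $z$ under the flow of $\Gamma$ at time
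$i/n$. These points are not random. Thus
$$
M_i(z)=\sum_{i'\leq i}\big(Y_{i'}-\EE\,Y_{i'}\big)(z_{i'-1})
$$
is a sum of at most $n$ independent vectors of mean zero, whose $d$th moments
are $O(n^{-d})$ for every $d$. In the expansion of $\EE|M_i(z)|^{2d}$, only the
$O(n^d)$ terms in which no index occurs exactly once can be non-zero. Hence
$\EE|M_i(z)|^{2d}=O(n^{-d})$, and the probability that $|M_i(z)|>n^{-1/3}$ is
$O(n^{-d/3})$, uniformly in $i$ and $z$.

Take a $1/n$-net in $\T\times[-n^b,n^b]$ with $O(n^{b+2})$ points, and take
$d>3(b+3)$. Then, with probability tending to $1$,
\begin{equation}
\label{eq:event2}
|M_i(z)|\leq n^{-1/3}\qquad\text{for all $i$ and all $z$ in the net.}
\end{equation}
For each large $n$, fix an outcome satisfying both \eqref{eq:event1} and
\eqref{eq:event2}.

By \eqref{eq:event1} with $s=2$, we have $q_i=O(\sqrt n)$. So the functions
$G^{(i)}$ are indeed waves when $n$ is large. Moreover, \eqref{eq:event1} gives
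$$
\sum_i\|Y_i\|_s=O(1)\ \text{ for every }s,\qquad
\sum_i\|Y_i\|_1^2=O(1/n).
$$
Let $W_0=\varphi^1_{G^{(n)}}\circ\dots\circ\varphi^1_{G^{(1)}}$. By
\eqref{eq:comp}, $W_0^{\pm1}=\id+O_*(1)$.

For $z$ in the net, let $z_0'=z$ and $z_i'=\varphi^1_{G^{(i)}}(z_{i-1}')$. Using
\eqref{eq:mean}, we have
$$
z_i=z_{i-1}+(\EE\,Y_i)(z_{i-1})+O(n^{-2}),\qquad
z_i'=z_{i-1}'+Y_i(z'_{i-1})+O(\|Y_i\|_1^2).
$$
Subtracting and summing, we obtain
$$
|z_i'-z_i|\leq\sum_{i'\leq i}C\|Y_{i'}\|_1\,|z'_{i'-1}-z_{i'-1}|
+|M_i(z)|+O(1/n).
$$
The discrete Gronwall inequality now gives $|W_0(z)-E(z)|=O(n^{-1/3})$ on the
net. Both maps are uniformly Lipschitz, and both are the identity for
$|y|\geq n^b$ by (W2). So the same bound holds on all of $\A$.

Let $D_0=W_0^{-1}\circ E$. Then $D_0-\id=O_*(1)$ and
$\|D_0-\id\|_0=O(n^{-1/3})$. The interpolation inequality
$\|\cdot\|_s\leq C_s\|\cdot\|_0^{3/4}\|\cdot\|_{4s}^{1/4}$ yields
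\begin{equation}
\label{eq:D0}
D_0=\id+O_*(n^{-1/4}).
\end{equation}

\subsection{Improving the approximation on a rectangle}
Let $e_i=n^{-2^i/4}$, and fix an integer $i_*\geq0$ with $2^{i_*}/4\geq k$.
Choose closed rectangles
$$
(1/16,15/16)\times(0,2c)\supset Q_0\supset Q_1\supset\dots\supset
Q_{i_*}=T^cQ',
$$
independent of $n$, each lying in the interior of the preceding one. For large
$n$ they are contained in $\{|y|\leq L/2\}$.

Suppose that $i<i_*$ and that $W_i$ is the composition of the time-one maps of
the last $O(n^2)$ waves, already chosen, such that $\|W_i-E\|_0\to0$ and
$$
D_i=W_i^{-1}\circ E=\id+O_*(e_i)\quad\text{on }Q_i .
$$
For $i=0$ this holds by \eqref{eq:D0}. We construct $W_{i+1}$.

Write $D_i-\id=(A_1,A_2)$. Since $D_i$ preserves area,
$\p_xA_1+\p_yA_2=O_*(e_i^2)$ on $Q_i$. Let $(x_*,y_*)$ be the center of $Q_i$,
and put
$$
\Xi(x,y)=\int_{y_*}^yA_1(x,y')\,dy'-\int_{x_*}^xA_2(x',y_*)\,dx' .
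$$
Then $\Xi=O_*(e_i)$ and $D_i=\id+X_\Xi+O_*(e_i^2)$ on $Q_i$.

Multiply $\Xi$ by a fixed cut-off function, supported in $Q_i$ and equal to $1$
near $Q_{i+1}$. From the result subtract its mean in $x$ times a fixed function
of $x$ which has integral $1$ and is supported in $[-1/16,1/16]$. We obtain a
function $\hat\Xi=O_*(e_i)$ on the torus $\T\times\R/2c\Z$. It has zero mean in
$x$ and equals $\Xi$ near $Q_{i+1}$. Its real Fourier series is therefore a sum
of plane waves
$$
\alpha\cos2\pi(mx+ly+\vartheta),\qquad m\neq0,\quad l\in\tfrac{1}{2c}\Z,
$$
and $\sum|\alpha|(|m|+|l|)^s=O(e_i)$ for every $s$.

Keep the $O(n^2)$ terms with $|m|,|l|\leq n$. The sum of the remaining terms is
$O_*(n^{-d})$ for every $d$. Assign to the terms we keep the indices $j$
immediately preceding those already used, and form the waves \eqref{eq:wave}
with the same parameters and with $\xi_j=0$. Near $Q_{i+1}$ these waves
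coincide with the plane waves. Let $C$ be the composition of their time-one
maps, applied in increasing order of the index. By \eqref{eq:Gnorm} and
\eqref{eq:comp}, $C^{\pm1}=\id+O_*(e_i)$ on $\A$, and
$$
C=\id+X_\Xi+O_*(e_i^2)=D_i+O_*(e_i^2)\quad\text{on }Q_{i+1}.
$$
Set $W_{i+1}=W_i\circ C$. Then $\|W_{i+1}-E\|_0\to0$. Since $e_i^2=e_{i+1}$, we
also have $D_{i+1}=C^{-1}\circ D_i=\id+O_*(e_{i+1})$ on $Q_{i+1}$. This
completes the induction step.

The number $i_*$ of steps does not depend on $n$. So we use $O(n^2)$ indices in
all, which is less than $N=n^3$ for large $n$. For the remaining indices take
$m_j=1$ and $\alpha_j=l_j=\xi_j=\vartheta_j=0$. Then $W=W_{i_*}$ has the
required properties. This proves Lemma \ref{lem:waves}, and with it all the
results of Section \ref{sec:main}. \qed

\begin{thebibliography}{AMM}

\bibitem[AMM]{AMM}
A. Agazzi, J. C. Mattingly and O. Melikechi, Random splitting of fluid models:
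ergodicity and convergence, arXiv:2201.06643.

\bibitem[AK]{AK}
D. V. Anosov and A. B. Katok, New examples in smooth ergodic theory. Ergodic
diffeomorphisms, \emph{Trans. Moscow Math. Soc.}, \textbf{23} (1970), 1--35.

\bibitem[BGH]{BGH}
P. Berger, N. Gourmelon and M. Helfter, Every diffeomorphism is a total
renormalization of a close to identity map, arXiv:2210.09064.

\bibitem[BT]{BT}
P. Berger and D. Turaev, Generators of groups of Hamiltonian maps,
arXiv:2210.14710.

\bibitem[Ca]{Ca}
E. Campbell, Random compiler for fast Hamiltonian simulation, \emph{Phys. Rev.
Lett.}, \textbf{123} (2019), 070503.

\bibitem[FH]{FH}
J. W. Fish and H. Hofer, Feral curves and minimal sets, \emph{Ann. of Math.},
\textbf{197} (2023), 533--738.

\bibitem[Gi1]{Gi1}
V. L. Ginzburg, An embedding $S^{2n-1}\to\R^{2n}$, $2n-1\geq7$, whose
Hamiltonian flow has no periodic trajectories, \emph{IMRN}, (1995), no. 2,
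83--98.

\bibitem[Gi2]{Gi2}
V. L. Ginzburg, A smooth counterexample to the Hamiltonian Seifert conjecture
in $\R^6$, \emph{IMRN}, (1997), no. 13, 641--650.

\bibitem[GG]{GG}
V. L. Ginzburg and B. Z. G\"urel, A $C^2$-smooth counterexample to the
Hamiltonian Seifert conjecture in $\R^4$, \emph{Ann. of Math.}, \textbf{158}
(2003), 953--976.

\bibitem[GTS]{GTS}
S. Gonchenko, D. Turaev and L. Shilnikov, Homoclinic tangencies of arbitrarily
high orders in conservative and dissipative two-dimensional maps,
\emph{Nonlinearity}, \textbf{20} (2007), 241--275.

\bibitem[Ha]{Ha}
J. Harrison, $C^2$ counterexamples to the Seifert conjecture, \emph{Topology},
\textbf{27} (1988), 249--278.

\bibitem[HP]{HP}
J. Harrison and C. Pugh, A remark on the loxodromic mapping conjecture,
\emph{Bull. Austral. Math. Soc.}, \textbf{45} (1992), 521--524.

\bibitem[He]{He}
M. R. Herman, Examples of compact hypersurfaces in $\R^{2p}$, $2p\geq6$, with
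no periodic orbits, in \emph{Hamiltonian systems with three or more degrees of
freedom}, NATO Adv. Sci. Inst. Ser. C, vol. 533, Kluwer, Dordrecht, 1999.

\bibitem[HZ]{HZ}
H. Hofer and E. Zehnder, \emph{Symplectic invariants and Hamiltonian dynamics},
Birkh\"auser, Basel, 1994.

\bibitem[HL]{HL}
U. L. Hryniewicz and P. Le Calvez, Local 3D Weinstein conjecture, Preprint
2026, arXiv:2611.39584.

\bibitem[Ke]{Ke}
E. Kerman, New smooth counterexamples to the Hamiltonian Seifert conjecture,
\emph{J. Symplectic Geom.}, \textbf{1} (2002), 253--268.

\bibitem[KuG]{KuG}
G. Kuperberg, A volume-preserving counterexample to the Seifert conjecture,
\emph{Comment. Math. Helv.}, \textbf{71} (1996), 70--97.

\bibitem[KuK]{KuK}
K. Kuperberg, A smooth counterexample to the Seifert conjecture, \emph{Ann. of
Math.}, \textbf{140} (1994), 723--732.

\bibitem[Mo]{Mo}
J. Moser, On the volume elements on a manifold, \emph{Trans. Amer. Math. Soc.},
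\textbf{120} (1965), 286--294.

\bibitem[Ra]{Ra}
P. H. Rabinowitz, Periodic solutions of Hamiltonian systems, \emph{Comm. Pure
Appl. Math.}, \textbf{31} (1978), 157--184.

\bibitem[Sc]{Sc}
P. A. Schweitzer, Counterexamples to the Seifert conjecture and opening closed
leaves of foliations, \emph{Ann. of Math.}, \textbf{100} (1974), 386--400.

\bibitem[St]{St}
M. Struwe, Existence of periodic solutions of Hamiltonian systems on almost
every energy surface, \emph{Bol. Soc. Bras. Mat.}, \textbf{20} (1990), 49--58.

\bibitem[Tu]{Tu}
D. Turaev, Maps close to identity and universal maps in the Newhouse domain,
\emph{Comm. Math. Phys.}, \textbf{335} (2015), 1235--1277.

\bibitem[Vi]{Vi}
C. Viterbo, A proof of Weinstein's conjecture in $\R^{2n}$, \emph{Ann. Inst. H.
Poincar\'e Anal. Non Lin\'eaire}, \textbf{4} (1987), 337--356.

\bibitem[Wi]{Wi}
F. W. Wilson, On the minimal sets of non-singular vector fields, \emph{Ann. of
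Math.}, \textbf{84} (1966), 529--536.

\end{thebibliography}

\end{document}
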